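\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ol}{\overline}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}

\title[Algebraic independence of anticyclotomic $p$-adic $L$-functions]{On the algebraic independence of anticyclotomic $p$-adic $L$-functions}
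\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the non-zero anticyclotomic $p$-adic $L$-functions of Katz, Bertolini--Darmon--Prasanna, Brooks and Hsieh over a CM field are algebraically independent, provided that the associated Galois representations have linearly independent characters over the Galois closure of the field. For elliptic curves, this gives a generic form of the $p$-adic Schanuel conjecture for Heegner points. Along the anticyclotomic $\Z_p$-extension, their $p$-adic logarithms satisfy a given homogeneous polynomial relation for only finitely many characters, and the number of exceptions is bounded in terms of the degree of the relation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $p$-adic elliptic analogue of Schanuel's conjecture predicts that the $p$-adic logarithms of non-torsion algebraic points on geometrically non-isogenous elliptic curves are algebraically independent. For Heegner points in an anticyclotomic tower, the logarithms are values of $p$-adic $L$-functions. The conjecture therefore has a functional counterpart: are the anticyclotomic $p$-adic $L$-functions of different motives algebraically independent?

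We answer this question for Hecke characters of CM fields and for Rankin--Selberg convolutions of elliptic and Hilbert modular forms with theta series. The general statement is Theorem \ref{thm:padic}. Here we describe the case of elliptic curves.

Let $p$ be an odd prime and fix an isomorphism $\iota_p\colon\C\to\C_p$. Let $K$ be an imaginary quadratic field of class number $h$, and let $E_1,\dots,E_g$ be elliptic curves over $\Q$ of conductors $N_1,\dots,N_g$. Our hypotheses are:
\begin{itemize}
\item[(H1)] The discriminant of $K$ is odd and less than $-3$, and $p$ splits in $K$.
\item[(H2)] For each $i$, every prime factor of $N_i$ splits in $K$, and $p\nmid N_i\varphi(N_i)$.
\item[(H3)] The curves $E_i$ have no complex multiplication and are pairwise non-isogenous over $\Q$.
\end{itemize}

Write $K[p^r]$ for the ring class field of conductor $p^r$, and $\Gamma\simeq\Z_p$ for the Galois group of the anticyclotomic $\Z_p$-extension of $K$. Let $P_{i,r}\in E_i(K[p^r])$ be the Heegner points obtained from the CM points of \cite{CH} and a fixed modular parametrisation. Let $\log_{E_i}$ be the $p$-adic logarithm attached to a fixed invariant differential. Denote by $\mathfrak X$ the set of finite order characters of $\Gamma$ of conductor $p^r$ with $r\geq2$. For $\nu\in\mathfrak X$ of conductor $p^r$ and a character $\xi$ of the class group of $K$, put
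\[
y_{i,\xi}(\nu)=\sum_{\tau\in\Gal(K[p^r]/K)}(\xi\nu)(\tau)\,\log_{E_i}(P_{i,r}^{\tau})\in\C_p.
\]
These numbers form a $g\times h$ matrix $y(\nu)$.

\begin{thmA}
Assume (H1), (H2) and (H3). For every $\delta\geq1$ there is a constant $B(\delta)$ such that
\[
\#\{\nu\in\mathfrak X: P(y(\nu))=0\}\leq B(\delta)
\]
for every non-zero homogeneous polynomial $P$ of degree $\delta$ in $gh$ variables over $\C_p$. In particular, for all but finitely many $\nu$, every minor of $y(\nu)$ is non-zero.
\end{thmA}

Up to explicit factors, $y_{i,\xi}(\nu)$ is the value at $\nu$ of the square root $\cL_{i,\xi}$ of a $p$-adic $L$-function of Bertolini--Darmon--Prasanna (see \S5.1). After choosing a generator of $\Gamma$, we view $\cL_{i,\xi}$ as a power series in $T$. The group ring $\C_p[\Gamma]$ then becomes the span of the series $(1+T)^a$ with $a\in\Z_p$. Theorem A is a consequence of the following result.

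\begin{thmB}
Assume (H1), (H2) and (H3). Then the power series
\[
\cL_{i,\xi}\big((1+T)^e-1\big),
\]
for all $i$, all $\xi$ and all integers $e\geq1$, are algebraically independent over $\C_p[\Gamma]$. In particular, they are algebraically independent over $\C_p(T)$.
\end{thmB}

If a $p$-adic family of $L$-values reaches the half-plane of absolute convergence, one can try to move questions there, as is done for non-vanishing in \cite{DJR}. This is impossible for $\cL_{i,\xi}$, because all the values that it interpolates are central. We change the prime instead.

A polynomial relation among the $\cL_{i,\xi}$ gives a relation among the complex central values twisted by the powers $\psi^n$ of a Hecke character, and the latter relation does not involve the $p$-adic topology. The same central values are interpolated at every other split prime $\ell$. Replace $n$ by $n+t!$ and let $t$ tend to infinity. In the $\ell$-adic limit each normalised $L$-value comes back multiplied by its Euler factor at $\ell$. So the Euler factors carry relations to relations. A shortest relation must be an eigenvector for almost all of them, and this forces a linear relation among Galois characters.

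The principle that a hypothetical relation inherits Hecke symmetries, and is therefore degenerate, comes from the work of Sinnott \cite{Si} and Hida \cite{Hi} on $\mu$-invariants. There it is applied to rational functions and to Serre--Tate expansions, before one takes the Mellin transform. A product of Mellin transforms corresponds to a multiplicative convolution, so those independence theorems do not control non-linear relations among $p$-adic $L$-functions. The argument with a shortest relation is the one in Dedekind's lemma on characters. For its use with complex Euler products, see \cite{KMP}.

For a polynomial $P$ equal to a single variable, Theorem A is known: it is the non-vanishing theorem of \cite{CH}, which we use as an input. That theorem recovers, at split primes, the theorem of Cornut and Vatsal on Mazur's conjecture \cite{Co,Va}. For individual points, the non-vanishing of such logarithms is studied in \cite{BSW}. Angl\`es and Ranieri \cite{AR} proved a linear independence theorem modulo $p$ for Kubota--Leopoldt series. Luo and Ramakrishnan \cite{LR} showed that a newform is determined by its twisted central values, which amounts to excluding a linear relation with two terms. Corollary \ref{cor:central} excludes homogeneous relations of every degree among anticyclotomic central values. We know of no earlier algebraic independence theorem for anticyclotomic $p$-adic $L$-functions.

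Our results are generic. They do not prove Schanuel's conjecture for any individual $\nu$, and the constant $B(\delta)$ is not made explicit. The method also says nothing about relations modulo $p$ or relations involving derivatives.

Section 2 proves an independence criterion for sequences that can be interpolated at many primes. Section 3 recalls the interpolation of anticyclotomic $L$-values. The two are combined in Section 4, over any CM field. Theorems A and B are deduced in Section 5.

\medskip
\noindent\textbf{Notation.} A \emph{place above a prime $\ell$} means a field isomorphism $\iota\colon\C\to\C_\ell$, and we put $|z|_\iota=|\iota(z)|_\ell$. Every embedding into $\C_\ell$ of a number field contained in $\C$ extends to a place. A statement holds for \emph{sufficiently divisible} $n$ if it holds on $M\Z_{>0}$ for some $M\geq1$. For a tuple $x=(x_i)$ and a multi-index $\alpha$, we write $x^\alpha=\prod_i x_i^{\alpha_i}$. The absolute Galois group of a number field $L$ is $G_L$.

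\section{Sequences with Euler factors}

This section is elementary. The language of germs and Euler factors is set up in \S\S2.1--2.2, and the independence criterion is proved in \S2.3.

\subsection{Germs}
Let $\cS$ be the ring of complex sequences defined for sufficiently divisible $n$, two sequences being identified if they agree for sufficiently divisible $n$. We call its elements \emph{germs}. A germ is a unit if and only if its values are non-zero for sufficiently divisible $n$.

Let $\cE\subset\cS$ be the $\C$-algebra generated by $n$ and the germs $\lambda^n$ with $\lambda\in\C^\times$. The germ $\lambda^n$ depends only on the class of $\lambda$ in $G=\C^\times/\mu_\infty$, where $\mu_\infty$ is the group of roots of unity.

\begin{lm}\label{lm:domain}
The ring $\cE$ is isomorphic to the group ring $\C[n][G]$. In particular, it is an integral domain.
\end{lm}

\begin{proof}
If $\lambda_1,\dots,\lambda_r$ are distinct in $G$, then $\lambda_1^M,\dots,\lambda_r^M$ are distinct for every $M$. The sequences $m\mapsto m^a\lambda_j^{Mm}$ on $\Z_{>0}$ are then linearly independent, as one sees from the generalised eigenspaces of the shift. This proves the first assertion. The second holds because $G$ is a torsion-free abelian group.
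\end{proof}

We fix representatives for $G$. Every $c\in\cE$ is then uniquely a finite sum $\sum_\lambda c_\lambda(n)\lambda^n$ with polynomials $c_\lambda$. A \emph{subsum} of $c$ is obtained by omitting some of the $\lambda$. Each $c$ has finitely many subsums.

\subsection{Euler factors}
Let $\iota$ be a place above $\ell$. A germ $b$ is \emph{$\iota$-continuous} if, for sufficiently divisible $n$,
\[
\lim_{t\to\infty}|b(n+t!)-b(n)|_\iota=0.
\]
The $\iota$-continuous germs form a $\C$-algebra containing $n$. It contains $\lambda^n$ whenever $|\lambda|_\iota=1$. Indeed, the residue field of $\C_\ell$ is algebraic over the prime field, so that $\lambda^{t!}\to1$.

\begin{defn}\label{def:euler}
Let $A\in\cS$. An element $E\in\cE$ is an \emph{Euler factor of $A$ at $\iota$} if the following conditions hold.
\begin{itemize}
\item[(E1)] We have $E(n)=Q(x_1^n,\dots,x_d^n)$, where $Q$ is a complex polynomial with constant term $1$, and the $x_j$ are non-zero algebraic numbers which satisfy $|x_j|_\iota<1$ and are units at all primes not above $\ell$.
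\item[(E2)] For some $C\in\C^\times$, the germ $C^nE(n)A(n)$ is $\iota$-continuous.
\end{itemize}
\end{defn}

By (E1), $E(n)$ tends to $1$ for $|\cdot|_\iota$ as $n\to\infty$, so $E$ is a unit of $\cS$. It also follows from (E1) that $E$ is $\iota'$-continuous for every place $\iota'$ above a prime other than $\ell$. The constant $C$ in (E2) will absorb all periods, and no assumption is made on its absolute value.

\subsection{Relations}
Let $A=(A_1,\dots,A_g)$ be a tuple of germs. By a \emph{relation} we mean an identity
\begin{equation}\label{eq:rel}
\sum_{\alpha\in S}c_\alpha A^\alpha=0
\end{equation}
in $\cS$, where $S\subset\Z_{\geq0}^g$ is finite and non-empty and the $c_\alpha\in\cE$ are non-zero.

\begin{prop}\label{prop:sym}
Suppose that \eqref{eq:rel} holds and that each $A_i$ has an Euler factor $E_i$ at $\iota$. Then there are subsums $c_\alpha^\iota$ of the $c_\alpha$, not all zero, such that
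\begin{equation}\label{eq:rel2}
\sum_{\alpha\in S}c_\alpha^\iota E^\alpha A^\alpha=0.
\end{equation}
\end{prop}

\begin{proof}
Choose $C_i$ so that $B_i=C_i^nE_iA_i$ is $\iota$-continuous. Write $c_\alpha=\sum_\lambda c_{\alpha,\lambda}(n)\lambda^n$. Among the numbers $\lambda C^{-\alpha}$ with $c_{\alpha,\lambda}\neq0$, let $\eta$ be one of largest absolute value for $|\cdot|_\iota$. Put $z_{\alpha,\lambda}=\lambda C^{-\alpha}/\eta$. Dividing \eqref{eq:rel} by $\eta^n$ gives
\begin{equation}\label{eq:norm}
\sum_{\alpha,\lambda}c_{\alpha,\lambda}(n)\,z_{\alpha,\lambda}^n\,B(n)^\alpha E(n)^{-\alpha}=0.
\end{equation}

Choose $M$ so that, for all $n\in M\Z_{>0}$, the $E_i(n)$ are non-zero, \eqref{eq:norm} holds, and $B_i(n+t!)\to B_i(n)$. Fix such an $n$. For $t\geq M$ we may replace $n$ by $n+t!$ in \eqref{eq:norm}. As $t\to\infty$, we have
\[
c_{\alpha,\lambda}(n+t!)\to c_{\alpha,\lambda}(n),\qquad B_i(n+t!)\to B_i(n),\qquad E_i(n+t!)\to1
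\]
for $|\cdot|_\iota$. Moreover, $z_{\alpha,\lambda}^{n+t!}$ tends to $z_{\alpha,\lambda}^n$ if $|z_{\alpha,\lambda}|_\iota=1$, and to $0$ otherwise. Hence
\[
\sum_{|z_{\alpha,\lambda}|_\iota=1}c_{\alpha,\lambda}(n)\,z_{\alpha,\lambda}^n\,B(n)^\alpha=0.
\]
Multiply by $\eta^n$ and substitute $B_i=C_i^nE_iA_i$. This gives \eqref{eq:rel2} on $M\Z_{>0}$, where $c_\alpha^\iota$ is the subsum over the $\lambda$ with $|z_{\alpha,\lambda}|_\iota=1$. At least one of these subsums is non-zero, by the choice of $\eta$ and Lemma \ref{lm:domain}.
\end{proof}

\begin{thm}[Independence criterion]\label{thm:crit}
Let $A_1,\dots,A_g$ be units of $\cS$ and let $\cV$ be a set of places. Suppose that each $A_i$ has an Euler factor $E_{i,\iota}$ at each $\iota\in\cV$. If the $A_i$ are algebraically dependent over $\cE$, then there is a non-zero $m\in\Z^g$ such that
\[
\prod_{i=1}^gE_{i,\iota}^{m_i}=1
\]
for all $\iota\in\cV$, except those above finitely many primes.
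\end{thm}

\begin{proof}
Take a relation \eqref{eq:rel} with $\#S$ minimal. The $A_i$ are units, so $\#S\geq2$. Fix distinct $\alpha,\beta\in S$ and put $m=\alpha-\beta$.

Let $\iota\in\cV$ and write $E_\iota=(E_{i,\iota})_i$. Apply Proposition \ref{prop:sym}. By minimality, all the subsums in \eqref{eq:rel2} are non-zero. Multiply \eqref{eq:rel} by $c_\beta^\iota E_\iota^\beta$, multiply \eqref{eq:rel2} by $c_\beta$, and subtract. The term $A^\beta$ disappears, so by minimality all the remaining coefficients vanish. In the fraction field of $\cE$ we obtain
\[
E_\iota^m=\frac{c_\alpha\,c_\beta^\iota}{c_\beta\,c_\alpha^\iota}.
\]
There are only finitely many subsums, so $E_\iota^m$ takes finitely many values as $\iota$ varies.

Suppose that $\iota$ and $\iota'$ lie above different primes and give the same value. Then
\[
E_\iota^\alpha E_{\iota'}^\beta=E_\iota^\beta E_{\iota'}^\alpha.
\]
Replace $n$ by $n+t!$ and take the limit for $|\cdot|_{\iota'}$. The $E_{i,\iota}$ are $\iota'$-continuous, while the $E_{i,\iota'}$ tend to $1$. Thus $E_\iota^\alpha=E_\iota^\beta$, and the common value is $1$. Each of the finitely many values other than $1$ therefore occurs above a single prime.
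\end{proof}

\section{Anticyclotomic $L$-values}

This section collects the known results that we need. Conventions on characters are fixed in \S3.1, the $L$-values are listed in \S3.2, and their interpolation is recalled in \S3.3.

\subsection{Dominant characters}
Let $K$ be a CM field of degree $2d$ with maximal totally real subfield $F$ and Galois closure $\widetilde K$ over $\Q$. Let $\Sigma\subset\Hom(K,\C)$ be a CM type. For a place $\iota$ and $\sigma\in\Sigma$, define a prime of $K$ by
\[
w(\iota,\sigma)=\{a\in\cO_K:|\sigma(a)|_\iota<1\}.
\]
Its complex conjugate is written $\ol w(\iota,\sigma)$.

We regard Hecke characters as characters of ideals. An everywhere unramified Hecke character $\psi$ of $K$ is \emph{dominant of type $\kappa\in\Z_{>0}^\Sigma$} if it is trivial on the ideals of $F$ and
\[
\psi((a))=\prod_{\sigma\in\Sigma}\big(\ol{\sigma(a)}/\sigma(a)\big)^{\kappa_\sigma}\qquad(a\in K^\times).
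\]
Given a place $\iota$ above $\ell$, its avatar $\widehat\psi$ is the $\ell$-adic character of $G_K$ with $\widehat\psi(\Frob_w)=\iota\psi(w)$ for $w\nmid\ell$.

\begin{lm}\label{lm:val}
Let $\ell$ split completely in $K$, let $\iota$ be a place above $\ell$, and let $\psi$ be dominant of type $\kappa$. Then $x_\sigma=\psi(\ol w(\iota,\sigma))$ is algebraic and is a unit away from $\ell$. Moreover, $|x_\sigma|_\iota=\ell^{-\kappa_\sigma}$.
\end{lm}

\begin{proof}
Write $\ol w(\iota,\sigma)^h=(a)$, where $h$ is the class number. Then
\[
x_\sigma^h=\prod_{\tau\in\Sigma}\big(\ol{\tau(a)}/\tau(a)\big)^{\kappa_\tau},
\]
which proves the first assertion. Through $\iota$, the $2d$ embeddings of $K$ induce the $2d$ distinct primes above $\ell$. So $|\ol{\sigma(a)}|_\iota=\ell^{-h}$, and the images of $a$ under the other embeddings have absolute value $1$.
\end{proof}

\subsection{Four families}
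By an \emph{$L$-datum} we mean one of the objects (a)--(d) below. To each we attach complex numbers $L(\psi)$, defined for dominant $\psi$ of large type $\kappa$, polynomials $Q_w(X)$, defined for almost all primes $w$ of degree one, and a $p$-adic representation $\varrho$ of $G_K$. They are related by
\begin{equation}\label{eq:Q}
\iota_pQ_w(X)=\det\big(1-X\varrho(\Frob_w)\big).
\end{equation}

\smallskip
\noindent(a) \emph{Hecke characters.} Let $\lambda$ be a primitive Hecke character of $K$ such that
\[
\lambda((a))=\prod_{\sigma\in\Sigma}\sigma(a)^{-k}\big(\ol{\sigma(a)}/\sigma(a)\big)^{j_\sigma}
\]
for $a\equiv1$ modulo the conductor, where $k\geq1$ and $j_\sigma\in\Z$. Put $\lambda^*(\fa)=\lambda(\ol\fa)^{-1}(\mathrm N\fa)^{-1}$. We set $\varrho=\widehat\lambda\oplus\widehat{\lambda^*}$ and
\begin{align*}
L(\psi)&=\prod_{\sigma\in\Sigma}\Gamma(k+j_\sigma+\kappa_\sigma)\cdot L(0,\lambda\psi),\\
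Q_w(X)&=(1-\lambda(w)X)(1-\lambda^*(w)X).
\end{align*}

\smallskip
\noindent(b) \emph{Modular curves.} Let $F=\Q$ and let the discriminant $d_K$ be odd. Let $f=\sum a_mq^m$ be a cuspidal newform of weight $k\geq2$, level $N$ and character $\epsilon$, with Galois representation $\rho_f$. Assume that all prime factors of $N$ split in $K$. Let $\lambda=\chi^{-1}$, where $\chi$ is central critical for $f$, of infinity type $(k+j,-j)$ with $j\in\Z$ and of finite type $(c,\mathfrak N,\epsilon)$ in the sense of \cite{BDP}. Here $c$ is odd and prime to $Nd_K$. We set $\varrho=(\rho_f|_{G_K}\otimes\widehat\lambda)^{\oplus2}$ and, for $w$ of norm $\ell$,
\begin{align*}
L(\psi)&=\Gamma(k+j+\kappa)\,\Gamma(j+\kappa+1)\cdot L(f,\lambda\psi,0),\\
Q_w(X)&=\big(1-a_\ell\lambda(w)X+\epsilon(\ell)\ell^{k-1}\lambda(w)^2X^2\big)^2.
\end{align*}

\smallskip
\noindent(c) \emph{Shimura curves.} Take the data of (b) with $\epsilon$ trivial and $\chi$ unramified, but replace the splitting assumption by the following: $N$ is square-free, prime to $d_K$, and has a positive even number of inert prime factors. The definitions are the same as in (b).

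\smallskip
\noindent(d) \emph{Hilbert modular forms.} Let $\pi$ be the unitary automorphic representation of a Hilbert cuspidal newform over $F$ with even weights $k_\sigma\geq2$ and trivial central character. Assume that all primes dividing its conductor split in $K$. Let $\lambda$ be an anticyclotomic character of infinity type $(k/2,-k/2)$ in the sense of \cite{Hs2}. We set
\[
L(\psi)=\prod_{\sigma\in\Sigma}\Gamma(k_\sigma+\kappa_\sigma)\,\Gamma(\kappa_\sigma+1)\cdot L(\tfrac12,\pi_K\otimes\lambda\psi).
\]
The polynomial $Q_w$ is defined by $Q_w(\mathrm Nw^{-s})=L_w(s+\tfrac12,\pi_K\otimes\lambda)^{-2}$. The representation $\varrho$ is the sum of two copies of the corresponding twist of the Galois representation of $\pi$, restricted to $G_K$.

\subsection{Interpolation}
We need the interpolation formulas only in the following weak form.

\begin{thm}[Katz, Hida--Tilouine, Bertolini--Darmon--Prasanna, Brooks, Hsieh]\label{thm:int}
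Fix an $L$-datum and a dominant character $\psi$. For all but finitely many primes $\ell$ split completely in $K$ and every place $\iota$ above $\ell$, there is an $\ell$-adic $L$-function $\cL_\iota$, continuous for uniform convergence of $\ell$-adic characters, and there are $c,C\in\C^\times$ such that
\begin{equation}\label{eq:int}
\iota^{-1}\cL_\iota(\widehat\psi^n)=c\,C^n\,E_\iota(n)\,L(\psi^n)
\end{equation}
for sufficiently divisible $n$. Here
\begin{equation}\label{eq:E}
E_\iota(n)=\prod_{\sigma\in\Sigma}Q_{\ol w(\iota,\sigma)}\big(\psi(\ol w(\iota,\sigma))^n\big).
\end{equation}
\end{thm}

\begin{proof}
See \cite{Ka} and \cite[Thm.~II]{HT} for (a), \cite[\S5.2, Thm.~5.9 and Prop.~5.10]{BDP} for (b), \cite[\S8]{Br} for (c), and \cite[Thm.~A]{Hs2} for (d). Each construction starts from an arbitrary embedding of $\ol\Q\subset\C$ into $\C_\ell$, and we take the restriction of $\iota$. The CM type is ordinary at $\ell$ because $\ell$ splits completely. For sufficiently divisible $n$, the character $\widehat\psi^n$ factors through the anticyclotomic $\Z_\ell^d$-extension and lies in the range of interpolation.

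The cited formulas contain the $L$-value, the gamma factors of \S3.2 and the factor \eqref{eq:E}. Their other factors are of three kinds: non-zero constants; powers of periods and of other fixed non-zero numbers, with exponents affine in the infinity type; and values at fixed ideals, or local constants, of the twisted character. Since $\psi$ is unramified, each such factor has the form $c\,C^n$.
\end{proof}

\begin{cor}\label{cor:euler}
In the situation of Theorem \ref{thm:int}, $E_\iota$ is an Euler factor at $\iota$ of the germ $n\mapsto L(\psi^n)$.
\end{cor}

\begin{proof}
Condition (E1) follows from Lemma \ref{lm:val}. The character $\widehat\psi$ takes values in the units of a finite extension of $\Q_\ell$, so $\widehat\psi^{t!}$ tends to $1$ uniformly. Condition (E2) then follows from \eqref{eq:int} and the continuity of $\cL_\iota$.
\end{proof}

\section{Algebraic independence}

We now combine the two previous sections, for complex $L$-values in \S4.1 and for $p$-adic $L$-functions in \S4.2. Throughout, we fix $g$ $L$-data over $(K,\Sigma)$, possibly from different families, and write $L_i$, $Q_{i,w}$ and $\varrho_i$ for the attached objects. We consider the hypothesis:
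\begin{itemize}
\item[(ind)] The restrictions of $\tr\varrho_1,\dots,\tr\varrho_g$ to $G_{\widetilde K}$ are linearly independent over $\Q$.
\end{itemize}

\subsection{Complex $L$-values}

\begin{thm}\label{thm:complex}
Assume (ind). Let $\psi$ be dominant of type $\kappa$, and suppose that $\kappa_\sigma$ attains its minimum at a single $\sigma_0\in\Sigma$. Suppose that $L_i(\psi^n)\neq0$ for all $i$ and sufficiently divisible $n$. Then the germs
\[
A_{i,e}(n)=L_i(\psi^{en}),\qquad 1\leq i\leq g,\quad e\geq1,
\]
are algebraically independent over $\cE$.
\end{thm}

\begin{proof}
Suppose that finitely many of these germs are dependent. They are units of $\cS$. Apply Corollary \ref{cor:euler} to the characters $\psi^e$. For almost all completely split $\ell$ and every $\iota$ above $\ell$, the germ $A_{i,e}$ has the Euler factor
\[
E_{i,e,\iota}(n)=\prod_{\sigma\in\Sigma}Q_{i,\ol w(\iota,\sigma)}(x_\sigma^{en}),\qquad x_\sigma=\psi(\ol w(\iota,\sigma)).
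\]
By Theorem \ref{thm:crit}, there are integers $m_{i,e}$, not all zero, such that
\begin{equation}\label{eq:mult}
\prod_{i,e}E_{i,e,\iota}^{m_{i,e}}=1
\end{equation}
for almost all completely split $\ell$ and every $\iota$ above $\ell$.

Let $e_0$ be the least $e$ for which some $m_{i,e}$ is non-zero. Put $w=\ol w(\iota,\sigma_0)$ and write $Q_{i,w}(X)=1-t_i(w)X+\cdots$. By Lemma \ref{lm:val}, we have $|x_\sigma|_\iota<|x_{\sigma_0}|_\iota<1$ for $\sigma\neq\sigma_0$. As $n\to\infty$, the left-hand side of \eqref{eq:mult} is therefore
\[
1-\Big(\sum_im_{i,e_0}t_i(w)\Big)x_{\sigma_0}^{e_0n}+o\big(|x_{\sigma_0}|_\iota^{e_0n}\big)
\]
for $|\cdot|_\iota$. It follows that $\sum_im_{i,e_0}t_i(w)=0$.

As $\iota$ varies, $w$ runs through all primes of $K$ above $\ell$. By \eqref{eq:Q}, the continuous function $\sum_im_{i,e_0}\tr\varrho_i$ thus vanishes at the Frobenius elements of almost all primes of $\widetilde K$ of degree one. These elements are dense by the Chebotarev density theorem. The function vanishes on $G_{\widetilde K}$, which contradicts (ind).
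\end{proof}

\subsection{$p$-adic $L$-functions}
Suppose now that $\Sigma$ is ordinary at $\iota_p$. This means that the set $\Sigma_p$ of primes $w(\iota_p,\sigma)$, $\sigma\in\Sigma$, is disjoint from its complex conjugate. Avatars are taken with respect to $\iota_p$.

Let $\Gamma\simeq\Z_p^d$ be the Galois group of the anticyclotomic $\Z_p^d$-extension of $K$. It is the quotient of the ring class group of conductor $p^\infty$ by its finite torsion subgroup. Put $\Lambda=\cO_{\C_p}\ps{\Gamma}[1/p]$. This is an integral domain containing $\C_p[\Gamma]$. Its elements are analytic functions on the open polydisc of continuous characters of $\Gamma$. For $e\geq1$, let $[e]$ be the endomorphism of $\Lambda$ induced by $\gamma\mapsto\gamma^e$.

\begin{defn}\label{def:padic}
An element $\cL\in\Lambda$ is a \emph{$p$-adic $L$-function} of an $L$-datum if, for every dominant $\psi$ whose avatar factors through $\Gamma$, there is $u\in\cE$ such that
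\[
\iota_p^{-1}\cL(\widehat\psi^n)=u(n)L(\psi^n)
\]
for sufficiently divisible $n$.
\end{defn}

The measures attached to the four families satisfy this definition, with $u$ the product of $c\,C^n$ and the Euler factor at $p$. The definition does not depend on the choice of periods, and it is unaffected by removing finitely many Euler factors.

\begin{lm}\label{lm:line}
Let $H\in\Lambda$ be non-zero. There is a dominant character $\psi$, with the $\kappa_\sigma$ pairwise distinct and with avatar factoring through $\Gamma$, such that $H(\widehat\psi^n)\neq0$ for all but finitely many $n\geq1$.
\end{lm}

\begin{proof}
Let $h$ be the class number of $K$ and $b$ the number of its roots of unity. For $\sigma\in\Sigma$ and an ideal $\fa$ with $\fa^h=(a)$, put
\[
\psi_\sigma(\fa)=\big(\ol{\sigma(a)}/\sigma(a)\big)^b.
\]
A unit of the form $\ol a/a$ is a root of unity. So $\psi_\sigma$ is well defined and trivial on the ideals of $F$. Replace the $\psi_\sigma$ by a common power, so that their avatars factor through $\Gamma$ and take values in $1+p\cO_{\C_p}$.

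On the local units at $\Sigma_p$, the homomorphism $\log\widehat\psi_\sigma$ is a non-zero multiple of $\log\circ\,\iota_p\sigma$. Hence the $\log\widehat\psi_\sigma$ form a basis of $\Hom_{\Z_p}(\Gamma,\C_p)$. The map
\[
s=(s_\sigma)\longmapsto\prod_\sigma\widehat\psi_\sigma^{\,s_\sigma}
\]
therefore sends the closed unit polydisc of $\C_p^d$ onto a neighbourhood of the trivial character. The pullback of $H$ is a non-zero power series converging on that polydisc, so it does not vanish identically on $\Z_p^d$.

Tuples of distinct positive integers are dense in $\Z_p^d$. We can thus choose such a tuple $s$ with $H(\widehat\psi)\neq0$ for $\psi=\prod_\sigma\psi_\sigma^{s_\sigma}$. The function $n\mapsto H(\widehat\psi^n)$ is given by a power series converging on the closed unit disc, and it is non-zero at $n=1$. By Strassmann's theorem it has finitely many zeros.
\end{proof}

\begin{thm}\label{thm:padic}
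Assume (ind). For each $i$, let $\cL_i\in\Lambda$ be a non-zero $p$-adic $L$-function of the $i$-th datum. Then the elements $[e]\cL_i$, for $1\leq i\leq g$ and $e\geq1$, are algebraically independent over $\C_p[\Gamma]$.
\end{thm}

\begin{proof}
Suppose that
\[
\sum_{\alpha\in S}a_\alpha\prod_{i,e}([e]\cL_i)^{\alpha_{i,e}}=0,
\]
where $S$ is finite and non-empty and the $a_\alpha\in\C_p[\Gamma]$ are non-zero. Choose $\psi$ by Lemma \ref{lm:line}, applied to $H=\prod_\alpha a_\alpha\prod_i\cL_i$.

The germs $\iota_p^{-1}a_\alpha(\widehat\psi^n)$ are then non-zero elements of $\cE$. Let $u_i$ be as in Definition \ref{def:padic}. The product $u_i(n)L_i(\psi^n)$ is non-zero for sufficiently divisible $n$, so the same holds for both factors. Evaluating the relation at $\widehat\psi^n$ gives
\[
\sum_{\alpha\in S}\Big(\iota_p^{-1}a_\alpha(\widehat\psi^n)\prod_{i,e}u_i(en)^{\alpha_{i,e}}\Big)\prod_{i,e}L_i(\psi^{en})^{\alpha_{i,e}}=0.
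\]
The coefficients are non-zero elements of $\cE$. This contradicts Theorem \ref{thm:complex}.
\end{proof}

\begin{remark}
(1) The hypothesis $\cL_i\neq0$ is necessary, and it has been studied extensively. See \cite{Hi,Hs1} for (a), \cite{CH,Hs2} for (b) and (d), and \cite[Thm.~5.7]{Bu} for (c).

(2) If $K/\Q$ is Galois, then (ind) says that there is no multiplicative relation among the Euler products of the $\varrho_i$. Some such condition is needed. In (a), the characters $\lambda$ and $\lambda^*$ give the same $\varrho$, and their $L$-values are related by the functional equation. In (b), if $f$ has complex multiplication by $K$, then the $L$-value is a product of two Hecke $L$-values.
\end{remark}

\section{Heegner points}

We return to the setting of the introduction and assume (H1), (H2) and (H3). The formula for the logarithms of Heegner points is recalled in \S5.1 and applied in \S5.2.

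\subsection{The formula of Castella and Hsieh}
Let $f_i$ be the newform of $E_i$. For a class group character $\xi$, the pair $(f_i,\lambda)$ with $\lambda=\xi\,\mathrm N^{-1}$ is an $L$-datum of type (b), with $k=2$, $j=-1$ and $c=1$. Its values are
\begin{equation}\label{eq:LE}
L_{i,\xi}(\psi)=\Gamma(\kappa+1)\,\Gamma(\kappa)\cdot L(E_i/K,\xi\psi,1).
\end{equation}
Let $\cO$ be the ring of integers of a sufficiently large finite extension of the completed maximal unramified extension of $\Q_p$. The following theorem extends the main formula of \cite{BDP} to ramified characters.

\begin{thm}[Castella--Hsieh]\label{thm:CH}
There are non-zero elements $\cL_{i,\xi}\in\cO\ps{\Gamma}$ with the following properties.
\begin{enumerate}
\item The square $\cL_{i,\xi}^2$ is a $p$-adic $L$-function of the datum \eqref{eq:LE}.
\item For $\nu\in\mathfrak X$ of conductor $p^r$, we have
\[
\cL_{i,\xi}(\nu)=\mathfrak g(\nu)\,a_{i,\xi}\,\zeta_\xi^{\,r}\,y_{i,\xi}(\nu).
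\]
Here $\mathfrak g(\nu)\neq0$ is independent of $i$ and $\xi$, the constant $a_{i,\xi}\neq0$ is independent of $\nu$, and $\zeta_\xi^h=1$.
\end{enumerate}
\end{thm}

\begin{proof}
Take the measure of \cite[Def.~3.7]{CH} for $f_i$ and an unramified auxiliary character of infinity type $(1,-1)$. Twist it by $\xi$ and by the inverse of the auxiliary character, and project to $\Gamma$. Then (1) is \cite[Prop.~3.8]{CH}, the non-vanishing is \cite[Thm.~3.9]{CH}, and (2) is the weight two case of \cite[Thm.~4.9]{CH}.
\end{proof}

With the other normalisation of the reciprocity map, the right-hand side of (2) involves $y_{i,\xi^{-1}}(\nu^{-1})$. This only permutes the variables and the characters in Theorem A.

\subsection{Proofs of the main theorems}

\begin{lm}\label{lm:ind}
The $gh$ data \eqref{eq:LE} satisfy (ind).
\end{lm}

\begin{proof}
Here $\widetilde K=K$. By (H3), each $\rho_{f_i}$ is absolutely irreducible on every open subgroup of $G_\Q$. So it suffices to show that the representations $\rho_{f_i}|_{G_K}\otimes\xi$ are pairwise non-isomorphic.

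Suppose that $(i,\xi)$ and $(i',\xi')$ give isomorphic representations. By Faltings' theorem, $E_i$ and $E_{i'}$ are isogenous over the Hilbert class field of $K$. The group $G_\Q$ acts on $\Hom_{\ol\Q}(E_i,E_{i'})\simeq\Z$ by a character of order at most two. This character is unramified outside $d_K$, and also outside $N_iN_{i'}$. It is trivial by (H2), and so $i=i'$. An isomorphism between the two twists commutes with an open subgroup of $G_K$. It is therefore a scalar, and $\xi=\xi'$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem \ref{thm:CH}, Lemma \ref{lm:ind} and Theorem \ref{thm:padic}, the elements $[e]\cL_{i,\xi}^2$ are algebraically independent over $\C_p[\Gamma]$. Taking square roots does not change the transcendence degree of any finite subfamily.
\end{proof}

To obtain a uniform bound in Theorem A, we use a standard lemma.

\begin{lm}\label{lm:zeros}
Let $V$ be a finite-dimensional $\cO[1/p]$-subspace of $\cO\ps{T}[1/p]$. There is a constant $B$ such that every non-zero element of the $\C_p$-span of $V$ has at most $B$ zeros in the open unit disc.
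\end{lm}

\begin{proof}
The ring $\cO$ is a complete discrete valuation ring, so $V\cap\cO\ps{T}$ is a lattice in $V$. It is saturated in $\cO\ps{T}$, so the reductions of a basis are linearly independent. After a change of basis, these reductions have distinct orders of vanishing at $T=0$. Let $B$ be the largest of these orders.

Scale a non-zero $\C_p$-linear combination of the basis so that its largest coefficient is a unit. Its reduction is then non-zero and has order at most $B$. The Weierstrass preparation theorem gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $B$ be the constant of Lemma \ref{lm:zeros} for the span of the monomials of degree $\delta$ in the $\cL_{i,\xi}$. Given $P$ and a class $r$ modulo $h$, put
\[
H_r=P\big((a_{i,\xi}^{-1}\,\zeta_\xi^{-r}\,\cL_{i,\xi})_{i,\xi}\big).
\]
This series is non-zero by Theorem B, so it has at most $B$ zeros. Since $P$ is homogeneous, Theorem \ref{thm:CH} gives
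\[
H_r(\nu)=\mathfrak g(\nu)^\delta P(y(\nu))
\]
for $\nu\in\mathfrak X$ of conductor $p^r$. We may therefore take $B(\delta)=hB$.
\end{proof}

We end with the corresponding statement for complex central values.

\begin{cor}\label{cor:central}
Let $\psi$ be any dominant character of $K$. Then the vectors
\[
\big(L(E_i/K,\xi\psi^n,1)\big)_{i,\xi}\in\C^{gh},\qquad n\geq1,
\]
satisfy no non-zero homogeneous polynomial relation.
\end{cor}

\begin{proof}
For sufficiently divisible $n$, the characters $\widehat\psi^n$ factor through $\Gamma$, and they are pairwise distinct. Each $\cL_{i,\xi}$ has finitely many zeros, so $L_{i,\xi}(\psi^n)\neq0$ for sufficiently divisible $n$. The gamma factor in \eqref{eq:LE} is the same for all $(i,\xi)$. A homogeneous relation among the central values is thus a relation among the germs $L_{i,\xi}(\psi^n)$. This is excluded by Theorem \ref{thm:complex} and Lemma \ref{lm:ind}.
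\end{proof}

\end{document}
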